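\documentclass{amsart}
\usepackage{amsmath,amssymb,amsthm}
\usepackage{hyperref}
\numberwithin{equation}{section}

\newtheorem{thm}{Theorem}[section]
\newtheorem{lem}[thm]{Lemma}
\newtheorem{prop}[thm]{Proposition}
\newtheorem{cor}[thm]{Corollary}
\theoremstyle{definition}
\newtheorem{ex}[thm]{Example}
\theoremstyle{remark}
\newtheorem{remark}[thm]{Remark}

\newcommand{\Z}{\mathbb{Z}}
\newcommand{\Q}{\mathbb{Q}}
\newcommand{\C}{\mathbb{C}}
\newcommand{\F}{\mathbb{F}}
\newcommand{\PP}{\mathbb{P}}
\newcommand{\OO}{\mathcal{O}}
\newcommand{\un}{\underline}
\newcommand{\pa}{{}^{p}a}
\DeclareMathOperator{\SL}{SL}
\DeclareMathOperator{\GL}{GL}
\DeclareMathOperator{\Gr}{Gr}
\DeclareMathOperator{\Hom}{Hom}
\DeclareMathOperator{\Res}{Res}
\DeclareMathOperator{\ch}{ch}
\DeclareMathOperator{\st}{st}
\DeclareMathOperator{\Pl}{Pl}

\title{Lusztig's character formula fails for almost all weights}
\author{Claude}
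\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
We show that counter-examples to the expected bound in Lusztig's conjecture are typical. There is a constant $c>0$ such that, on almost every restricted alcove of a classical group of large rank $n$, Lusztig's formula is wrong for every prime between the Coxeter number and $\exp(n^c)$. In fact the predicted character has at least $\exp(n^c)$ distinct irreducible constituents. The proof uses crystal operators to reduce a random permutation to a prescribed pair of flags with a bounded number of steps, and orthogonal polynomials to find large torsion primes for such pairs.
\end{abstract}

\maketitle

\section{Introduction}

Let $G$ be a simply connected simple algebraic group over an algebraically closed field of characteristic $p$, with Coxeter number $h$. The simple modules $L(\lambda)$ of restricted highest weight determine all simple rational $G$-modules, and they are also the simple modules of the finite group $G(\F_p)$. If $p>h$, the translation principle leaves one unknown character for each restricted alcove. After rescaling, these alcoves do not depend on $p$. For $\SL_n$ there are $(n-1)!$ of them.

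To a regular dominant weight $\lambda$ Lusztig \cite{L80} attached a character $\chi(\lambda)$, an alternating sum of Weyl characters whose coefficients are values of affine Kazhdan--Lusztig polynomials. It is the character of the simple module of highest weight $\lambda$ for the quantum group at a $p$th root of unity \cite{KL,KT,ABG}, and hence a sum of irreducible characters of $G$. Lusztig's conjecture, in its usual form, asserts that $\chi(\lambda)=\ch L(\lambda)$ if $\lambda$ is restricted and $p>h$. For each root system this holds once $p$ is large enough \cite{AJS}, and Fiebig \cite{F} has given an explicit bound.

Williamson \cite{W17}, in part jointly with Kontorovich and McNamara, showed that the formula fails for $\SL_n$ at primes which are exponentially large in $n$. Goertzen, Lacabanne, Tubbenhauer and Vaz \cite{GLTV} have since found a counter-example of rank $O(\log p)$ for every large prime $p$. In both papers the highest weights are carefully constructed. This leaves open the possibility that, in the range for which it was proposed, the formula gives most of the irreducible characters.

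The closest result on typical behaviour is due to Baine and Tubbenhauer \cite{BT}. They show that, for a \emph{fixed} prime $p$, the intersection cohomology complex of almost every Schubert variety of large rank has $p$-torsion in its stalks or costalks. They locate a known example from $S_m$ as a consecutive pattern in a random element of $S_n$, which requires $n$ to be larger than $m!$. With $m$ of order $\log p$ this reaches only primes of size $n^{o(1)}$, and so it says nothing about $p>h$. In this paper we show that Lusztig's formula is almost always false in a long range of primes above $h$.

\subsection{Main result}

We say that a property holds for \emph{almost all} members of a finite set depending on $n$ if the proportion of exceptions tends to zero as $n\to\infty$.

\begin{thm}\label{thm:main}
There is a constant $c>0$ with the following property. Let $G$ be one of $\SL_n$, $\mathrm{Sp}_{2n}$, $\mathrm{Spin}_{2n+1}$ and $\mathrm{Spin}_{2n}$. On almost every restricted alcove of $G$ the following holds: for every prime $h<p\le \exp(n^c)$ and every weight $\lambda$ in the alcove, $\chi(\lambda)$ has at least $\exp(n^c)$ distinct irreducible constituents. In particular $\ch L(\lambda)\ne\chi(\lambda)$.
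\end{thm}

The exceptional set of alcoves is the same for all these primes. For $\SL_n$ all alcoves contain the same number of weights, and the proportion of restricted weights which are regular is $\prod_{i<n}(1-i/p)$. Hence:

\begin{cor}
Let $n^3\le p\le\exp(n^c)$. Almost all of the $p^{n-1}$ simple modules of $\SL_n(\F_p)$ in characteristic $p$ have smaller dimension than Lusztig's conjecture predicts.
\end{cor}

We deduce Theorem \ref{thm:main} from a statement about the Hecke algebra of $S_n$. Express the $p$-canonical basis in terms of the Kazhdan--Lusztig basis as ${}^p\un H_y=\sum_x \pa_{x,y}\un H_x$.

\begin{thm}\label{thm:hecke}
There is a constant $c>0$ such that almost every $x\in S_n$ has the following property: for every prime $p\le\exp(n^c)$ there are at least $\exp(n^c)$ elements $y$ with $\pa_{x,y}\ne0$.
\end{thm}

\subsection{Matrices of bounded size}

The relative position of two partial flags is a matrix $A$ of non-negative integers, and complete flags give permutation matrices. The matrix $A$ also labels a simple module $L(A)$ for a KLR algebra over $\Q$. Let $\kappa_p(A)$ denote the number of non-isomorphic composition factors of its reduction modulo $p$. Theorem \ref{thm:hecke} is a lower bound for $\kappa_p$ of a random permutation matrix.

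We describe three operations on matrices which cannot increase $\kappa_p$. They allow us to pass from a random permutation matrix of size $n$ to any prescribed $r\times r$ \emph{monomial} matrix (one with a single non-zero entry in each row and column), provided that $r$ is fixed and the entries are at most a small power of $n$. The reason is that such a matrix is specified by boundedly many integers, and a random walk attains prescribed values of these with probability which is only polynomially small. Thus we need examples in which the number of rows does not grow with $p$:

\begin{prop}\label{prop:bounded}
There are constants $r$ and $C$ such that for every prime $p$ there is an $r\times r$ monomial matrix $A$ with entries at most $C(\log p)^3$ and $\kappa_p(A)\ge2$.
\end{prop}

There are far fewer such matrices than primes, so a single matrix has to account for a great many primes. We achieve this with a large intersection form, which Jacobi polynomials split into summands indexed by subsets of an interval. The sum-product theorem of Glibichuk and Konyagin \cite{GK} then finds a summand which vanishes modulo $p$.

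\subsection{Note to the reader}

Our constant $c$ is very small. We do not know whether Theorem \ref{thm:main} holds for all primes up to $e^{cn}$, and we do not improve the known bounds on the largest prime for which the formula fails at some weight. Apart from standard results on KLR algebras, parity sheaves and algebraic groups, the proof uses the theorem of \cite{GK} and the limit law for the longest rows of a Plancherel partition. Both are stated where they are needed.

\subsection{Structure of the paper}

\begin{description}
\item[\S\ref{sec:klr}] Background on KLR algebras, crystals and parity sheaves.
\item[\S\ref{sec:red}] We establish the three reductions.
\item[\S\ref{sec:forms}] We realise pairings attached to quivers as intersection forms.
\item[\S\ref{sec:ex}] We prove Proposition \ref{prop:bounded}.
\item[\S\ref{sec:proof}] We prove Theorem \ref{thm:hecke}.
\item[\S\ref{sec:lusztig}] We deduce Theorem \ref{thm:main}.
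\item[\S\ref{app}] We prove the estimate on random tableaux used in \S\ref{sec:proof}.
\end{description}

\section{KLR algebras}\label{sec:klr}

Let $R_\nu$ be the KLR algebra over $\Z$ for the quiver with vertices $\Z$ and arrows $i\to i+1$, and for the dimension vector $\nu$. We consider finite-dimensional graded modules over $\Q$ or $\F_p$, and ignore grading shifts. The following facts hold over both fields \cite{KhL,LV}.

\begin{enumerate}
\item[(K1)] A module has a character, which is a sum of words in the alphabet $\Z$. Simple modules are absolutely simple and self-dual, and their characters are linearly independent.
\item[(K2)] The induction product $\circ$ is exact, and left adjoint to the exact restriction functor $\Res$. The character of $M\circ N$ is the shuffle product of the characters of $M$ and $N$, and $(M\circ N)^*\cong N^*\circ M^*$. The Grothendieck ring embeds in the shuffle algebra, and so is a commutative domain.
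\item[(K3)] Let $D$ be simple and let $m$ be maximal such that some word of $D$ begins with $i^m$. The restriction of $D$ to $R_{m\alpha_i}\otimes R_{\nu-m\alpha_i}$ is $L(i^m)\boxtimes D'$, where $L(i^m)$ is the simple module of dimension $m!$ and $D'$ is simple. The same holds at the right-hand end of words.
\end{enumerate}

By a \emph{matrix} we mean an array $A=(a_{ij})_{i,j\ge1}$ of non-negative integers, only finitely many of which are non-zero. The matrix units are denoted $E_{ij}$. Let $L_{ij}$ be the one-dimensional module over $\Q$ with word $(1-i,2-i,\dots,j-1)$. Let $M(A)$ be the induction product of $a_{ij}$ copies of $L_{ij}$ for all $i,j$, in any order in which $L_{ij}$ precedes $L_{i'j'}$ whenever $i<i'$ and $j>j'$. For example, one may order the factors by increasing $i$, or by decreasing $j$. The isomorphism class of $M(A)$ does not depend on the order. It has a simple head $L(A)$, which occurs once as a composition factor, and the other composition factors are modules $L(B)$, where $B$ has the same row and column sums as $A$ \cite{Z,KR}. We write $\overline{L(A)}$ for a reduction of $L(A)$ modulo $p$, so that $\kappa_p(A)$ is the number of its non-isomorphic composition factors.

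\subsection{Crystals}\label{sec:crystal}

The \emph{reading word} of $A$ is
\[
w(A)=1^{a_{11}}2^{a_{21}}3^{a_{31}}\cdots\;1^{a_{12}}2^{a_{22}}3^{a_{32}}\cdots\;\cdots.
\]
Regard each letter $i+1$ as an opening bracket and each letter $i$ as a closing bracket. The \emph{row move} $\mathsf R_i$ moves all entries corresponding to unmatched letters $i+1$ from row $i+1$ to row $i$, keeping them in their columns. The \emph{column move} $\mathsf C_j$ is defined by transposition; it involves only columns $j$ and $j+1$. These moves describe the modules $D'$ of (K3) for $D=L(A)$. Removing as many letters $-i$ as possible on the left gives $L(\mathsf R_iA)$, and removing as many letters $j$ as possible on the right gives $L(\mathsf C_jA)$ \cite{R,V}.

Let $P(A)$ be the insertion tableau of $w(A)$. The RSK correspondence $A\mapsto(P(A),P(A^t))$ is a bijection between matrices and pairs of semistandard tableaux of equal shape. Column moves preserve $P(A)$, and $A$ is fixed by all column moves if and only if the $j$th row of $P(A^t)$ is filled with $j$ for all $j$ (see \cite{vL}). So repeated column moves take $A$ to the unique matrix with the same tableau $P(A)$ which is fixed by all column moves. The column sums of this matrix are the row lengths of $P(A)$. The transposed statements hold for row moves.

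\subsection{Parity sheaves}\label{sec:parity}

Let $\OO_A$ be the orbit of the complex representation of our quiver which has $a_{ij}$ indecomposable summands with support $[1-i,j-1]$. The orbits $\OO_A$ with given row and column sums form an open subset of the space of representations. It consists of those representations whose maps are injective to the left of the vertex $0$ and surjective to its right. These are the same thing as pairs of partial flags in the space at $0$, and the $a_{ij}$ are the dimensions of the bigraded pieces. Fixing the first flag, we may also regard the $\OO_A$ as the orbits of a parabolic subgroup on a partial flag variety.

Let $\mathcal E_B$ be the indecomposable parity sheaf over $\Z_p$ attached to $\OO_B$ \cite{JMW}. Let $d_{A,B}$ be the number of summands of $\mathcal E_B\otimes\Q_p$ which are shifts of $\mathrm{IC}(\OO_A)$. By a theorem of Maksimau \cite{M}, the KLR algebra is the extension algebra of Lusztig's complexes, and its indecomposable projective modules correspond to the parity sheaves. In characteristic zero $\mathrm{IC}(\OO_A)$ corresponds to the projective cover of $L(A)$ \cite{Ka}. By Brauer reciprocity, the $d_{A,B}$ are the composition multiplicities of $\overline{L(A)}$ (compare \cite{W14}). Thus
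\begin{equation}\label{eq:kappa}
\kappa_p(A)=\#\{B\mid d_{A,B}\ne0\}.
\end{equation}
If $A$ and $B$ are the permutation matrices of the Schubert cells labelled by $x$ and $y$, then $d_{A,B}=\pa_{x,y}(1)$.

\section{Three reductions}\label{sec:red}

\begin{lem}\label{lem:moves}
Row moves and column moves do not increase $\kappa_p$. In particular, deleting a zero column does not increase $\kappa_p$.
\end{lem}

\begin{proof}
Apply the restriction functor of (K3) for $L(A)$ to a composition series of $\overline{L(A)}$. Every word of a composition factor $D$ is a word of $L(A)$. Hence the restriction of $D$ is zero or simple, by (K3) over $\F_p$. So each $D$ accounts for at most one composition factor of $\overline{L(\mathsf R_iA)}$, or of $\overline{L(\mathsf C_jA)}$. If column $j$ is zero then $\mathsf C_j$ interchanges columns $j$ and $j+1$, which gives the last claim.
\end{proof}

\begin{lem}\label{lem:cut}
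Suppose that $A=A'+A''$ is obtained by cutting $A$ between two consecutive rows, or between two consecutive columns. Then $\kappa_p(A)\ge\kappa_p(A')\kappa_p(A'')$.
\end{lem}

\begin{proof}
Suppose first that $A'$ consists of the rows $i\le t$, so that $M(A)=M(A')\circ M(A'')$. Let $\Res$ be the corresponding restriction. Every word of $M(A'')$ begins with a letter $\le -t$, and no such letter occurs in a word of $M(A')$. It follows from the shuffle formula that
\begin{equation}\label{eq:unmixed}
\Res(D'\circ D'')\cong D'\boxtimes D''
\end{equation}
for any modules $D'$, $D''$ (over either field) whose words occur in $M(A')$, $M(A'')$ respectively. Now $L(A)$ is a quotient of $L(A')\circ L(A'')$, so adjunction and \eqref{eq:unmixed} give $\Res L(A)\cong L(A')\boxtimes L(A'')$.

Let $D$ be a composition factor of $\overline{L(A)}$ with $\Res D\neq0$, and let $D'\boxtimes D''$ be a simple submodule of $\Res D$. Then $D$ is a quotient of $D'\circ D''$, so $\Res D=D'\boxtimes D''$ by \eqref{eq:unmixed}. Hence the $\kappa_p(A')\kappa_p(A'')$ distinct composition factors of $\Res\overline{L(A)}$ come from distinct factors $D$.

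For columns, let $A'$ consist of the columns $j>t$. Every word of $M(A')$ ends with a letter which does not occur in $M(A'')$, and the same argument applies.
\end{proof}

Fix $r\geq 1$. For $s\ge0$ let $J_s=\sum_{t=1}^rE_{r+1-t,s+t}$ be the anti-diagonal $r\times r$ matrix placed in columns $s+1,\dots,s+r$.

\begin{lem}\label{lem:frozen}
Suppose that $A$ vanishes outside the first $r$ rows, and in columns $s+2,\dots,s+r$. Then $\kappa_p(A+fJ_s)\ge\kappa_p(A)$ for all $f\ge1$.
\end{lem}

\begin{proof}
Put $Z=L(fJ_s)$. We will show that
\begin{equation}\label{eq:frozen}
Z\circ L(A)\cong L(A+fJ_s).
\end{equation}
(This is a form of the known multiplicativity of frozen minors in the dual canonical basis \cite{Ki}.)

\emph{Step 1:} Let $i\le r$ and $j\notin\{s+2,\dots,s+r\}$. We claim that $Z\circ L_{ij}$ is simple. No word of $Z$ or of $L_{ij}$ ends with one of the letters $s+1,\dots,s+r-1$. So if $L(B)$ is a composition factor of $Z\circ L_{ij}$, then $B$ is fixed by $\mathsf C_{s+1},\dots,\mathsf C_{s+r-1}$. Also $B$ has the row and column sums of $fJ_s+E_{ij}$. By \S\ref{sec:crystal}, the block of $B$ in columns $s+1,\dots,s+r$ is determined by a tableau of shape $(f^r)$ or $(f+1,f^{r-1})$ with entries $\le r$. The first $f$ columns of such a tableau are forced, so the block is $fJ_s$ or $fJ_s+E_{i',s+1}$ for some $i'$. The row sums now give $B=fJ_s+E_{ij}$. This factor occurs only once in $M(fJ_s)\circ L_{ij}$, which proves the claim. By (K1) and (K2), it follows that $Z\circ L_{ij}\cong L_{ij}\circ Z$.

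\emph{Step 2:} Write $A=A'+A''$, where $A'$ lies in the columns $>s+r$ and $A''$ lies in the columns $\le s+1$. By Step 1, both $Z\circ M(A)$ and $M(A)\circ Z$ are isomorphic to $M(A')\circ Z\circ M(A'')$, which is a quotient of $M(A+fJ_s)$. Hence $Z\circ L(A)$ and its dual $L(A)\circ Z$ are both quotients of $M(A+fJ_s)$. So the head and the socle of $Z\circ L(A)$ are both isomorphic to $L(A+fJ_s)$. This composition factor occurs once, and \eqref{eq:frozen} follows.

\emph{Step 3:} Let $D$ run over the distinct composition factors of $\overline{L(A)}$. The classes $[\overline Z][D]$ are linearly independent, because the Grothendieck ring is a domain. By \eqref{eq:frozen} they lie in the span of the composition factors of $\overline{L(A+fJ_s)}$. The lemma follows.
\end{proof}

\section{Intersection forms}\label{sec:forms}

Let $\Gamma$ be a finite quiver without oriented cycles or isolated vertices. For each vertex $v$ fix integers $0\le\beta_v\le\alpha_v$ with $\alpha_v\ge1$. Put $\Gr_\Gamma=\prod_v\Gr(\beta_v,\C^{\alpha_v})$, and let $\mathcal U_v$ and $\mathcal Q_v$ be the tautological sub-bundles and quotient bundles. Consider the bilinear form
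\[
I_\Gamma(\phi,\psi)=\int_{\Gr_\Gamma}\phi\,\psi\prod_{v\to w}e\bigl(\Hom(\mathcal U_v,\mathcal Q_w)\bigr)
\]
on $H^*(\Gr_\Gamma,\Z)$, where $e$ denotes the Euler class. A representation of $\Gamma$ gives a section of the bundles involved, whose zeros are its subrepresentations of dimension $\beta$. We say that a form \emph{degenerates} at $p$ if its rank over $\F_p$ is smaller than its rank over $\Q$.

\begin{prop}\label{prop:forms}
Let $r$ be twice the number of arrows of $\Gamma$. There is an $r\times r$ monomial matrix $A$, whose non-zero entries are among the $\alpha_v$, such that $\kappa_p(A)\ge2$ whenever $I_\Gamma$ degenerates at $p$.
\end{prop}

As in \cite{W17b}, we construct a map with a smooth fibre and compute its normal bundle.

\begin{proof}
\emph{Step 1:} We subdivide $\Gamma$. Order the vertices so that every arrow points to its smaller end, and order the arrows arbitrarily. Let $H$ be the set of the $r$ pairs $(v,t)$, where $v$ is an end of the arrow $t$. Let $<_1$ be the lexicographic order on $H$ which compares vertices first, and $<_2$ the one which compares arrows first. A \emph{link of the first kind} is a pair $(g,g')$ of elements of $H$ with the same vertex, such that $g'$ is the successor of $g$ for $<_1$. A \emph{link of the second kind} is a pair with the same arrow, such that $g'$ is the successor of $g$ for $<_2$.

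Let $\Gamma'$ have vertex set $H$ and an arrow $g'\to g$ for each link, and give $(v,t)$ the dimensions $(\beta_v,\alpha_v)$. The product of the Euler classes for the links of the first kind is the class of the diagonal $\Gr_\Gamma\subset\Gr_{\Gamma'}$. The links of the second kind restrict to the arrows of $\Gamma$. Hence $I_{\Gamma'}$ is the pull-back of $I_\Gamma$ along a surjection, and the two forms degenerate at the same primes.

\emph{Step 2:} We construct the map. Let $V=\bigoplus_{g\in H}V_g$, where $V_g=\C^{\alpha_g}$. For $U=(U_g)\in\Gr_{\Gamma'}$ define a flag $F(U)$ in $V$, indexed by $H\times\{0,1\}$, by
\[
F(U)_{g,0}=U_g\oplus\bigoplus_{g'<_1g}V_{g'},\qquad F(U)_{g,1}=\bigoplus_{g'\le_1g}V_{g'}.
\]
Define $F'(U)$ in the same way using $<_2$. The members $(g,1)$ form flags $F$ and $F'$ which do not depend on $U$. Let $A$ be the relative position of $F$ and $F'$. It is a monomial matrix with entries $\alpha_g$. We view $\OO_A$ as the orbit of $F'$ under the stabiliser of $F$, in the variety $\mathcal X$ of flags of the type of $F'$.

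All pairs $(F(U),F'(U))$ lie in a single $\GL(V)$-orbit $\Omega$. Choose a shortest sequence of adjacent transpositions which takes the first order on $H\times\{0,1\}$ to the second. It gives a Bott--Samelson resolution $\widetilde\Omega\to\overline\Omega$, which is an isomorphism over $\Omega$. A point of $\widetilde \Omega$ is a sequence of flags, each differing from the last in at most one member. Let $\widetilde{\mathcal X}$ be the variety of triples $(E,\omega,E')$, where $\omega\in\widetilde\Omega$ has image $(D,D')$, and:
\begin{itemize}
\item $E$ is a flag of the type of $D$ which refines $F$;
\item $E$ and $D$ agree, except perhaps at the members $(g,1)$ for links $(g,g')$ of the first kind;
\item $E'$ is a flag of the type of $D'$, and they agree except perhaps at the members $(g,1)$ for links $(g,g')$ of the second kind.
\end{itemize}
Let $\pi:\widetilde{\mathcal X}\to\mathcal X$ record the members $(g,1)$ of $E'$. The variety $\widetilde{\mathcal X}$ is a tower of Grassmann bundles. The complex $\pi_*\Z_p$ is obtained from a skyscraper sheaf by pulling back and pushing forward along projections of partial flag varieties. Hence it is a direct sum of shifts of parity sheaves \cite[\S4.1]{JMW}.

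\emph{Step 3:} We find the fibre over $F'$. Write $V_{\le v}$ for the sum of the $V_g$ with vertex $\le v$, define $V_{<v}$ similarly, and write $V^{\le t}$ for the sum of the $V_g$ with arrow $\le t$. At a point of the fibre, every $V_{\le v}$ is a member of $D$ and every $V^{\le t}$ is a member of $D'$. Let $g=(v,t)$. Then $V_{<v}\subset D_{g,1}\subset V_{\le v}$. Dimensions of intersections can only go up on passing from $\Omega$ to $\overline\Omega$, so
\[
\dim (D_{g,1}\cap V^{\le t})\ge\dim(F(U)_{g,1}\cap V^{\le t})=\dim(V_{\le v}\cap V^{\le t}).
\]
Therefore $D_{g,1}$ contains $V_{<v}+(V_{\le v}\cap V^{\le t})=F(U)_{g,1}$, and equals it by dimension. Thus $D=E$. Exchanging the roles of vertices and arrows gives $D'=E'$.

It follows that $D=F(U)$ and $D'=F'(U')$ for some $U,U'$. The intersection $D_{g,0}\cap D'_{g,0}$ is the direct sum of $U_g\cap U'_g$ and a space independent of $U$ and $U'$. Comparing with $\Omega$ again, we get $U=U'$. In particular $(D,D')\in\Omega$, and $\pi^{-1}(F')=\Gr_{\Gamma'}$.

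\emph{Step 4:} By Step 3 and equivariance, $\pi^{-1}(\OO_A)$ is the open subset $(D,D')\in\Omega$ of the sub-tower $\{D=E,\ D'=E'\}$. Its normal bundle is filtered by the tangent bundles of the Grassmannians in which the members $(g,1)$ are allowed to move. On $\pi^{-1}(F')$ these are the bundles $\Hom(\mathcal Q_g,\mathcal U_{g'})$, one for each link $(g,g')$. They are dual to the bundles defining $I_{\Gamma'}$. By the self-intersection formula, the direct sum of the intersection forms of $\pi$ along $\OO_A$ is $\pm I_{\Gamma'}$.

By \cite[\S3]{JMW}, the rank of $I_{\Gamma'}$ over $\F_p$ is the number of summands of $\pi_*\Z_p$ which are shifts of $\mathcal E_A$. Its rank over $\Q$ is the number of summands of $\pi_*\Q_p$ which are shifts of $\mathrm{IC}(\OO_A)$. If the second number is larger, then $d_{A,B}\neq0$ for some $B\ne A$. Now apply \eqref{eq:kappa}.
\end{proof}

\begin{ex}\label{ex:kronecker}
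Let $\Gamma$ have two vertices and two parallel arrows, with $\alpha=(p,p)$ and $\beta=(1,1)$. The Euler class is the square of the diagonal in $\PP^{p-1}\times\PP^{p-1}$, which is $p$ times the class of a point. We obtain a $4\times4$ monomial matrix with entries $p$ and $\kappa_p\ge2$. Compare Polo's examples, described in \cite[\S3]{BT}.
\end{ex}

\section{Examples of bounded size}\label{sec:ex}

In this section we prove Proposition \ref{prop:bounded}.

\subsection{The quiver}

Fix positive integers $K$, $a$, $k\le a$ and $N_1,\dots,N_K$. The vertices of $\Gamma$ are as follows, where $1\le j\le K$ and $1\le l\le5$:
\[
\begin{array}{c|ccccccc}
v&Y_j&X_j&W_j&U_{jl}&o&\zeta&\zeta'\\ \hline
\beta_v&a&a+1&a+1&k&0&1&K-1\\
\alpha_v&N_j+a&N_j+a+1&N_j+a+2&N_j+a+2&a+1&2&K
\end{array}
\]
There are $15K$ arrows, in two groups:
\begin{gather}
Y_j\to X_j,\qquad Y_j\to W_j,\qquad W_j\to X_j,\qquad U_{jl}\to W_j;\label{eq:first}\\
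U_{jl}\to o,\qquad W_j\to\zeta,\qquad Y_j\to\zeta'.\label{eq:second}
\end{gather}

We choose linear maps for the arrows \eqref{eq:first}, dropping the index $j$. Let $\mathcal S_d$ be the space of forms of degree $d$ in two variables $s,t$. Place $\mathcal S_{N+a-1}$ at $Y$, $\mathcal S_{N+a}$ at $X$, and $\mathcal S_{N+a}\oplus\C$ at $W$ and at each $U_l$. The four maps are $f\mapsto tf$, $f\mapsto(sf,0)$, the projection and the identity. Denoting subspaces by the names of their vertices, a subrepresentation is given by
\[
tY\subset X,\qquad sY\subset W\subset X\oplus\C,\qquad U_l\subset W.
\]

In particular $\dim(sY+tY)\le a+1$. This forces $Y=f\mathcal S_{a-1}$ for some $f\in\mathcal S_N$, and so $X=f\mathcal S_a$. Indeed, this is clear if $a=1$. If $a\ge2$ then $sY\cap tY=stY'$ with $\dim Y'\ge a-1$ and $sY'+tY'\subset Y$. Since $\dim (sY'+tY')>\dim Y'$, we get $\dim Y'=a-1$ and $Y=sY'+tY'$, and induction applies to $Y'$.

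So the subrepresentations form a tower. The form $f$ gives a point of $\PP^N$, on which $Y=\OO(-1)^{\oplus a}$. Next, $W/sY$ is a line in $\OO(-1)\oplus\OO$. Finally, each $U_l$ is a $k$-plane in $W$. The tower has dimension $N+1+5k(a+1-k)$. This is the expected dimension, because the Grassmannians have total dimension
\[
aN+(a+1)N+(a+1)(N+1)+5k(N+a+2-k),
\]
and the bundles for \eqref{eq:first} have total rank $aN+a(N+1)+(a+1)N+5k(N+1)$.

Let $T$ be the product of the $K$ towers with $\PP^1\times\PP^{K-1}$. Let $T_0$ be the product of the $K$ projective line bundles with $\PP^1\times\PP^{K-1}$, so that $T\to T_0$ is a fibre product of $5K$ Grassmann bundles. Let $\xi_j$, $z$ and $z'$ be the hyperplane classes of $\PP^{N_j}$, $\PP^1$ and $\PP^{K-1}$, and let $\eta_j=-c_1(W_j/sY_j)$. Then $\eta_j(\eta_j-\xi_j)=0$. The Chern roots of $W_j^*$ are $\xi_j$, repeated $a$ times, and $\eta_j$.

The product of the Euler classes for \eqref{eq:first} is a positive multiple of the class of $T$. The restriction $H^*(\Gr_\Gamma,\Z)\to H^*(T,\Z)$ is surjective, since $\xi_j=c_1(X_j^*)-c_1(Y_j^*)$ and $\eta_j=c_1(W_j^*)-c_1(Y_j^*)$. Hence $I_\Gamma$ degenerates at $p$ if the following form on $H^*(T,\Z)$, given by the arrows \eqref{eq:second}, does so:
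\begin{equation}\label{eq:IT}
I_T(\phi,\psi)=\int_T\phi\,\psi\,\prod_{j,l}c_k(U_{jl}^*)^{a+1}\prod_j(\xi_j+z)^a(\eta_j+z)(\xi_j+z')^a.
\end{equation}

\subsection{Orthogonal polynomials}

Let $p>2a+1$ be prime and put $\Lambda=\Z_{(p)}[\xi,\eta]/(\eta^2-\xi\eta)$. The substitutions $\eta=\xi$ and $\eta=0$ identify $\Lambda$ with the ring of pairs of elements of $\Z_{(p)}[\xi]$ which agree modulo $\xi$. For a Laurent series in $x^{-1}$, let $[x^{-1}]$ denote the coefficient of $x^{-1}$. Define a $\Lambda$-bilinear form on $\Lambda[x]$ by
\[
\langle f,g\rangle=[x^{-1}]\,\frac{f(x)g(x)\,x^{a+1}}{(x-\xi)^a(x-\eta)}.
\]

\begin{lem}\label{lem:jacobi}
There are pairwise orthogonal monic polynomials $P_0,\dots,P_a\in\Lambda[x]$ with $\deg P_i=i$, and units $\gamma_i\in\Z_{(p)}^\times$, such that $\theta_i=\langle P_i,P_i\rangle$ satisfies
\[
\theta_i|_{\eta=\xi}=\gamma_i\,\xi^{2i+1},\qquad \theta_i|_{\eta=0}=\frac{a-i}{a+1+i}\,\gamma_i\,\xi^{2i+1}.
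\]
\end{lem}

\begin{proof}
Put $w_m=x^m(x-\xi)^{-m}$. The two substitutions turn the form into $[x^{-1}]fg\,w_m$, with $m=a+1$ and $m=a$ respectively. The Rodrigues formula for Jacobi polynomials suggests
\[
P_i^{(m)}=\frac{i!}{(2i)!}\,w_m^{-1}\,\frac{d^i}{dx^i}\bigl(w_m\,x^i(x-\xi)^i\bigr).
\]
By the Leibniz rule this is a homogeneous polynomial of degree $i$ in $\Z_{(p)}[x,\xi]$. It reduces to $x^i$ modulo $\xi$. Hence the pair $(P_i^{(a+1)},P_i^{(a)})$ is a monic polynomial $P_i\in\Lambda[x]$. Integrating by parts $i$ times gives
\[
[x^{-1}]\,P_i^{(m)}g\,w_m=(-1)^i\frac{i!}{(2i)!}\,[x^{-1}]\,g^{(i)}(x)\,x^{2i}(1-\xi/x)^{i-m}.
\]
This vanishes if $\deg g<i$. If $g$ is monic of degree $i$, it equals
\[
(-1)^i\binom{2i}{i}^{-1}\binom{m+i}{2i+1}\xi^{2i+1}.
\]
For $m=a+1$ the coefficient is a unit. The ratio of the coefficients for $m=a$ and $m=a+1$ is $(a-i)/(a+1+i)$.
\end{proof}

For a $k$-element subset $S\subset\{0,\dots,a\}$ put
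\[
\varrho(S)=\prod_{i\in S}\frac{a-i}{a+1+i},\qquad d(S)=\sum_{i\in S}(2i+1).
\]

\begin{lem}\label{lem:number}
Let $S_{jl}$ be $k$-element subsets of $\{0,\dots,a\}$. Put $u_j=\prod_l\varrho(S_{jl})$ and $d_j=\sum_ld(S_{jl})$. Suppose that $N_j=d_j+2a-1$ for all $j$, and that
\begin{equation}\label{eq:cong}
u_1+\dots+u_K\equiv K(a+1)\pmod p.
\end{equation}
Then $I_\Gamma$ degenerates at $p$.
\end{lem}

\begin{proof}
Consider one of the Grassmann bundles $\Gr(k,W)$, and let $x_1,\dots,x_k$ be the Chern roots of $U^*$. Let $\Delta$ be their Vandermonde determinant. The classes
\[
P_S=\Delta^{-1}\det\bigl(P_i(x_m)\bigr)_{i\in S,\,1\le m\le k}
\]
are unitriangularly related to the Schur polynomials. So they form a basis of the cohomology of $\Gr(k,W)$ over that of the base, with coefficients in $\Z_{(p)}$. We claim that the push-forward of $P_SP_{S'}c_k(U^*)^{a+1}$ is
\begin{equation}\label{eq:push}
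(-1)^{\binom k2}\det\bigl(\langle P_i,P_{i'}\rangle\bigr)_{i\in S,\,i'\in S'}.
\end{equation}
Indeed, let $q(x)=\prod(x-y_m)$, where the $y_m$ are the Chern roots of $W^*$, treated as indeterminates. The push-forward of a symmetric polynomial $\phi$ is
\[
(-1)^{\binom k2}\sum_{|I|=k}\frac{\phi(y_I)\,\Delta(y_I)^2}{\prod_{m\in I}q'(y_m)},
\]
and $\sum_m g(y_m)/q'(y_m)=[x^{-1}]\,g/q$. Now \eqref{eq:push} follows from the Cauchy--Binet formula, on specialising $q$ to $(x-\xi)^a(x-\eta)$.

By Lemma \ref{lem:jacobi}, the class \eqref{eq:push} is zero if $S\ne S'$, and $\pm\prod_{i\in S}\theta_i$ if $S=S'$. Therefore $I_T\otimes\Z_{(p)}$ is an orthogonal direct sum of forms on $H^*(T_0,\Z_{(p)})$, one for each choice of $5K$ subsets. The summand for our subsets $S_{jl}$ is $(\phi,\psi)\mapsto\pm\int_{T_0}\phi\,\psi\prod_j\Theta_j$, where
\[
\Theta_j=(\xi_j+z)^a(\eta_j+z)(\xi_j+z')^a\prod_l\prod_{i\in S_{jl}}\theta_i(\xi_j,\eta_j).
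\]
Each $\Theta_j$ is a homogeneous polynomial of degree $N_j+2$, and $\dim T_0=\sum_j(N_j+2)$. So this summand vanishes except on $H^0\times H^0$, where it is given by the number $\pm\int\prod_j\Theta_j$.

Push-forward along the $j$th projective line bundle is $\phi\mapsto(\phi|_{\eta_j=\xi_j}-\phi|_{\eta_j=0})/\xi_j$, computed on representatives in $\Lambda[z,z']$. Up to a unit it takes $\Theta_j$ to
\[
\xi_j^{d_j-1}(\xi_j+z)^a(\xi_j+z')^a\bigl(\xi_j+(1-u_j)z\bigr).
\]
The coefficient of $\xi_j^{N_j}$ here is $(a+1-u_j)z+az'$. Multiplying over $j$ and taking the coefficient of $z(z')^{K-1}$, we find that our number is a unit times
\[
a^{K-1}\sum_{j=1}^K(a+1-u_j).
\]
This is non-zero because $u_j<1$, and it is divisible by $p$ by \eqref{eq:cong}. The ranks of the other summands cannot increase on reduction, so $I_T$ degenerates at $p$.
\end{proof}

\subsection{Choice of parameters}

We use the following case ($n=5$, $\varepsilon=1/2$) of the main theorem of Glibichuk and Konyagin \cite{GK}.

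\begin{thm}\label{thm:GK}
There is an absolute constant $K$ such that, if $\mathcal R\subset\F_p$ and $|\mathcal R|>p^{2/9}$, then every element of $\F_p$ is a sum of $K$ products of five elements of $\mathcal R$.
\end{thm}

\begin{proof}[Proof of Proposition \ref{prop:bounded}]
Take $K$ as in Theorem \ref{thm:GK}, and $r=30K$. First let $p$ be large. Put $a=\lceil(\log p)^2\rceil$ and let $k$ be the largest integer with $(2a^2)^k<p$. Then $k\sim\log p/(4\log\log p)$. Let $\Pi$ be the set of $0\le i<a$ such that $a+1+i$ is prime. The prime number theorem gives $|\Pi|/k\sim2\log p$.

Consider the fractions $\varrho(S)$ for $k$-element subsets $S\subset\Pi$. The numerator of $\varrho(S)$ is at most $a^k$ and has no prime factor larger than $a$. The denominator is at most $(2a)^k$, and is a product of primes larger than $a$ which determine $S$. So these fractions are distinct, and they remain distinct modulo $p$ because $(2a^2)^k<p$. Their number is
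\[
\binom{|\Pi|}{k}\ge\Bigl(\frac{|\Pi|}{k}\Bigr)^k\ge(\log p)^k=p^{1/4+o(1)}.
\]
By Theorem \ref{thm:GK} we can choose the $S_{jl}$ so that \eqref{eq:cong} holds. Define $N_j$ as in Lemma \ref{lem:number}. Then $I_\Gamma$ degenerates at $p$, and all $\alpha_v$ are $O(ak)=O((\log p)^3)$. Proposition \ref{prop:forms} gives the required matrix.

For the finitely many remaining primes, take the block sum of the matrix of Example \ref{ex:kronecker} with an identity matrix, apply Lemma \ref{lem:cut}, and increase $C$.
\end{proof}

\section{Proof of Theorem \ref{thm:hecke}}\label{sec:proof}

Fix $r$ and $C$ as in Proposition \ref{prop:bounded}. We identify a word $w=i_1i_2\cdots i_\ell$ with the matrix $\sum_tE_{i_t,t}$, whose reading word is $w$.

Let $M$ be a large integer and put $f=M^2$. A \emph{target} is a monomial matrix $A=\sum_{s=1}^rm_sE_{i_s,s}$ of size $r\times r$ with $1\le m_s\le M$. There are at most $(rM)^r$ targets. A word is \emph{of type $A$} if it is a concatenation $w_1\cdots w_r$ with
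\[
P(w_s)=P(fJ_0+m_sE_{i_s,1})\qquad\text{for all }s.
\]
All words of type $A$ have letters in $\{1,\dots,r\}$. They all have the same length, which is at most $2r^2M^2$.

\begin{lem}\label{lem:type}
If $w$ is of type $A$ then $\kappa_p(w)\ge\kappa_p(A)$ for all $p$.
\end{lem}

\begin{proof}
Suppose that $w_s$ starts in column $t_s+1$. The matrix $fJ_0+m_sE_{i_s,1}$ is fixed by all column moves. So by \S\ref{sec:crystal}, column moves within the individual words $w_s$ take $w$ to
\[
\sum_{s=1}^r\bigl(fJ_{t_s}+m_sE_{i_s,t_s+1}\bigr).
\]
Remove the summands $fJ_{t_s}$ one at a time, and then delete the zero columns. The result is $A$. By Lemmas \ref{lem:moves} and \ref{lem:frozen}, no step increases $\kappa_p$.
\end{proof}

\begin{lem}\label{lem:prob}
There is a constant $b$ such that, for all large $M$ and every target $A$, a uniformly random word in $\{1,\dots,r\}$ of the appropriate length is of type $A$ with probability at least $M^{-b}$.
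\end{lem}

\begin{proof}
Write $\dim\mu$ for the number of standard tableaux of shape $\mu$. If $\mu$ has at most $e$ parts, the Frobenius formula says that
\begin{equation}\label{eq:frob}
\dim\mu=|\mu|!\;\frac{\prod_{i<j}(l_i-l_j)}{\prod_il_i!},\qquad l_i=\mu_i+e-i\quad(1\le i\le e).
\end{equation}
Put $m=m_s$ and $\ell=rf+m$. The number of choices for $w_s$ is $\dim\mu$, where $\mu=(f+m,f,\dots,f)$ has $r$ parts. By \eqref{eq:frob},
\[
\dim\mu\ge\frac1{(\ell+r)^{r^2}}\cdot\frac{(rf)!}{(f!)^r}\prod_{t=1}^m\frac{rf+t}{f+t}.
\]
The central multinomial coefficient is at least $r^{rf}/(rf+1)^r$. Each of the $m\le M$ factors of the last product is at least $r/(1+1/M)$. Hence
\[
r^{-\ell}\dim\mu\ge\tfrac13(\ell+r)^{-r^2}(rf+1)^{-r}.
\]
This is at least a fixed negative power of $M$. Now multiply over $s$.
\end{proof}

\begin{proof}[Proof of Theorem \ref{thm:hecke}]
Let $x$ be a uniformly random permutation matrix of size $n$. Apply row moves until none has any effect, and call the resulting word $y$. Let $u$ be the word obtained from $y$ by deleting all letters larger than $r$. By Lemmas \ref{lem:moves} and \ref{lem:cut}, we have $\kappa_p(x)\ge\kappa_p(y)\ge\kappa_p(u)$ for all $p$.

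Put $L=\lfloor n^{1/22}\rfloor$ and $M=\lfloor L^{1/(b+5)}\rfloor$. By Proposition \ref{prop:iid} in the appendix, at the cost of an error $o(1)$ in probability we may assume that the first $L$ letters of $u$ are independent and uniform. For large $n$ they contain at least $M^{b+2}$ disjoint blocks of length $2r^2M^2$. Fix a target $A$. By Lemma \ref{lem:prob}, the number of blocks which begin with a word of type $A$ is a binomial variable with mean at least $M^2$. By Chernoff's bound it is less than $M$ with probability at most $e^{-M^2/8}$. Summing over targets, we see that with probability $1-o(1)$ the word $u$ contains $M$ disjoint factors of type $A$, for every target $A$.

Assume that this happens, and let $p$ be any prime with $C(\log p)^3\le M$. Proposition \ref{prop:bounded} gives a target with $\kappa_p(A)\ge2$. Cut $u$ at the ends of the $M$ factors of type $A$. Lemmas \ref{lem:moves}, \ref{lem:cut} and \ref{lem:type} give $\kappa_p(x)\ge2^M$. By \eqref{eq:kappa}, the theorem holds for any $c<1/(66(b+5))$.
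\end{proof}

\section{Lusztig conjecture}\label{sec:lusztig}

We now deduce Theorem \ref{thm:main}. Let $p>h$. By the translation principle \cite[II.7]{J}, the number of distinct irreducible constituents of $\chi(\lambda)$ depends only on the alcove containing $\lambda$.

\subsection{Special linear groups}

Let $G=\SL_n$, with weight lattice $X$ and root lattice $\Z\Phi$. Let $\rho$ be the half-sum of the positive roots and put $\st=(p-1)\rho$. It follows from Soergel's work \cite{S} that, for $x,y\in S_n$,
\begin{equation}\label{eq:soergel}
[\chi(\st+x\rho):\ch L(\st+y\rho)]=\pa_{x,y}(1);
\end{equation}
see \cite[\S\S7--8]{W17}. Write $\st+x\rho=\lambda_x+p\nu_x$, with $\lambda_x$ restricted and $\nu_x$ dominant.

\begin{lem}\label{lem:restricted}
The number of distinct irreducible constituents of $\chi(\lambda_x)$ is at least $\#\{y\mid\pa_{x,y}\ne0\}$.
\end{lem}

\begin{proof}
By Lusztig's tensor product theorem \cite{L89}, $\chi(\st+x\rho)$ is the product of $\chi(\lambda_x)$ and the Frobenius twist of the Weyl character of $\nu_x$. By Steinberg's tensor product theorem, multiplying $\ch L(\mu)$ by a Frobenius twist produces only constituents whose highest weights have the same restricted part as $\mu$. So by \eqref{eq:soergel}, if $\pa_{x,y}\ne0$ then $\chi(\lambda_x)$ has a constituent whose highest weight has restricted part $\lambda_y$.

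It remains to see that the $\lambda_y$ are distinct. If $\lambda_y=\lambda_{y'}$ then $y\rho-y'\rho$ lies in $pX\cap\Z\Phi$, which equals $p\Z\Phi$ as $p\nmid n$. Its coordinates in $\Z^n$ have absolute value less than $n<p$. Hence $y=y'$.
\end{proof}

In terms of the dot action, $\st+x\rho=p\rho+x\cdot0$. So $\lambda_x$ lies in the unique restricted alcove which is a translate by $pX$ of the alcove containing $x\cdot0$. After rescaling, this alcove is independent of $p$. The alcoves containing the $n!$ weights $x\cdot0$ represent the orbits of $p\Z\Phi$ on alcoves, and $[X:\Z\Phi]=n$. Hence each restricted alcove arises from exactly $n$ elements $x$. Theorem \ref{thm:main} for $\SL_n$ now follows from Theorem \ref{thm:hecke} and Lemma \ref{lem:restricted}.

\subsection{Other classical groups}

Each of the other groups $G$ has a standard Levi subgroup with derived group $\SL_n$. Write $\lambda'$ for the restriction of a weight $\lambda$ to $\SL_n$. Fix a regular restricted weight $\lambda$, and truncate characters to those weights which differ from $\lambda$ by an element of the root lattice of $\SL_n$. For $\mu\le\lambda$, this takes $\ch L(\mu)$ to $\ch L(\mu')$ or to zero \cite[II.2.11]{J}. The same argument for the quantum group shows that it takes $\chi(\lambda)$ to $\chi(\lambda')$. So $\chi(\lambda)$ has at least as many distinct constituents as $\chi(\lambda')$.

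The restricted alcoves of $G$ have equal volume, and they tile the box in which $0<\langle\lambda+\rho,\alpha^\vee\rangle<p$ for all simple roots $\alpha$. This box is the product of an interval with the box for $\SL_n$, and each alcove of $G$ projects into an alcove of $\SL_n$. Hence the same number of restricted alcoves of $G$ lie over each restricted alcove of $\SL_n$. This completes the proof of Theorem \ref{thm:main}. \qed

\begin{remark}
If $p>\binom n2$, a $p$-restricted partition with fewer than $n$ parts has size less than $p^2$. The James conjecture for Schur algebras then predicts that the corresponding simple module has the same character as its quantum analogue (see \cite[\S8]{W17}). Thus for $n^3\le p\le\exp(n^c)$ that conjecture fails for almost all such partitions.
\end{remark}

\appendix

\section{The longest rows of a random tableau}\label{app}

\subsection{Statement of the result}

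Fix $r$. As in \S\ref{sec:proof}, let $y$ be the word obtained from a uniformly random permutation matrix by row moves, and let $u$ be its subword of letters $\le r$.

\begin{prop}\label{prop:iid}
Let $L=\lfloor n^{1/22}\rfloor$. With probability $1-o(1)$ the word $u$ has at least $L$ letters. The law of its first $L$ letters has total variation distance $o(1)$ from the uniform law on $\{1,\dots,r\}^L$.
\end{prop}

For a bounded number of letters, results of this kind are due to Marciniak, Ma\'slanka and \'Sniady \cite{MMS}; see also \cite[Proposition 2]{O}. We need $L$ to be a power of $n$.

Let $\Pl(\lambda)=(\dim\lambda)^2/|\lambda|!$ be the Plancherel measure. We use the following theorem \cite{BOO,Jo,O}. For a Plancherel partition $\lambda$ of $n$, the variables $n^{-1/6}(\lambda_i-2\sqrt n)$ with $i\le r+1$ converge jointly in law to the largest points of the Airy point process. These points are almost surely distinct. So if we put $g=n^{1/7}$, then with probability $1-o(1)$
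\begin{equation}\label{eq:gaps}
\lambda_i-\lambda_{i+1}\ge2g\qquad\text{for all }i\le r.
\end{equation}

\subsection{Proof of Proposition \ref{prop:iid}}

By \S\ref{sec:crystal}, $y$ is a word all of whose suffixes have content a partition. There are $\dim\lambda$ such words of content $\lambda$, and each arises from $\dim\lambda$ permutations. Let $\lambda^{(t)}$ be the content of the last $t$ letters of $y$. Then $\lambda^{(0)},\dots,\lambda^{(n)}$ is the Plancherel growth process, and each $\lambda^{(t)}$ has law $\Pl$. Given $\lambda^{(n)}$ and the first $n-t$ letters of $y$, the next letter is $i$ with probability
\begin{equation}\label{eq:step}
\dim(\lambda^{(t)}-\varepsilon_i)/\dim\lambda^{(t)},
\end{equation}
where $\varepsilon_i$ is the $i$th coordinate vector.

Put $\delta=g^{-1/3}=n^{-1/21}$. Call a partition $\lambda$ \emph{spread} if $\lambda_i-\lambda_{i+1}\ge g$ for all $i\le r$. Call a spread partition \emph{balanced} if $\dim(\lambda-\varepsilon_i)\le e^\delta\dim(\lambda-\varepsilon_j)$ for all $i,j\le r$.

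\begin{lem}\label{lem:balanced}
With probability $1-o(1)$, every $\lambda^{(t)}$ which is spread is balanced.
\end{lem}

\begin{proof}
Fix $t\le n$ and distinct $i,j\le r$. Let $\lambda$ be a spread partition of $t$, and put
\[
\mu(s)=\lambda-\varepsilon_j+s(\varepsilon_j-\varepsilon_i),\qquad\varphi(s)=\log\dim\mu(s).
\]
For $0\le s\le g/4$ and large $n$, $\mu(s)$ is a partition of $t-1$ whose first $r$ gaps are at least $g/3$. In \eqref{eq:frob} only $l_i$ and $l_j$ depend on $s$. They are at least $g/3$, and each has distance at least $g/3$ from all the other $l_m$, which are distinct integers. Hence the second differences of $\varphi$ are
\[
O\Bigl(\frac1g+\sum_{d\ge g/3}\frac1{d^2}\Bigr),
\]
and so have absolute value at most $C_1/g$ for an absolute constant $C_1\ge2$.

Suppose that $\lambda$ violates the inequality for $(i,j)$, that is, $\varphi(1)-\varphi(0)>\delta$. Put $s_0=\lfloor\delta g/(2C_1)\rfloor$. The first $s_0$ increments of $\varphi$ all exceed $\delta/2$, so $\varphi(s_0)\ge\varphi(0)+s_0\delta/2$. The branching rule gives $\dim\lambda\le t\dim\mu(0)$. Therefore
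\[
\Pl(\lambda)\le t\Pl(\mu(0))\le n\,e^{-s_0\delta}\Pl(\mu(s_0)).
\]
The map $\lambda\mapsto\mu(s_0)$ is injective, so these $\lambda$ have total measure at most $ne^{-s_0\delta}$. Sum over $t$, $i$ and $j$, and note that $s_0\delta\sim n^{1/21}/(2C_1)$.
\end{proof}

Now reveal $\lambda^{(n)}$, and then read $y$ from left to right. Suppose that $\lambda^{(n)}$ satisfies \eqref{eq:gaps}. Since $L\le g$, the word $u$ has at least $L$ letters, and the content of the unread part of $y$ remains spread until $L$ of them have been read. For $m\le L$, condition on the position of the $m$th letter of $u$ in $y$, and on everything revealed before it. If the content of the unread part is balanced, then by \eqref{eq:step} the law of this letter is within $O(\delta)$ of the uniform law. We can therefore couple the first $L$ letters of $u$, one at a time, with independent uniform letters. By \eqref{eq:gaps} and Lemma \ref{lem:balanced}, the two sequences differ with probability at most $O(L\delta)+o(1)=o(1)$. \qed

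\end{document}
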